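\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\qed}{\rule{7pt}{7pt}}
\newenvironment{proof}{\noindent{\bf Proof}\hspace*{1em}}{\qed\bigskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}}{\qed\bigskip}
\newenvironment{remark}{\noindent{\bf Remark}\hspace*{1em}}{\bigskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}

\title{The size of Kakeya sets over arbitrary finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kakeya conjecture is known to hold over finite fields, over
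$\Z/N\Z$ and over $\F_q[x]/(x^h)$. We determine exactly which families
of finite rings, commutative or not, satisfy it. The only obstruction
is a monic integer polynomial all of whose values on the ring have a
large annihilator. In its absence, Kakeya sets in $R^n$ have
cardinality $|R|^{(1-o(1))n}$, uniformly in $n$. In particular, the
conjecture holds over the finite quotients of every finitely generated
commutative ring, with the error term $O(1/\log\log|R|)$ in the
exponent. This error term is optimal already for the quotients of $\Z$.
\end{abstract}

Let $R$ be a finite ring with identity and let $M$ be a finite left
$R$-module. The main example is $M=R$. For $r\in R$ we write $M[r]$ for
the kernel of $r$ on $M$, so that $|M[r]|=|M/rM|$. Logarithms are to
base $2$.

\begin{definition}[Kakeya Set]
A {\em line} in direction $y\in M^n$ is a set
$x+Ry=\{x+ty : t\in R\}$ with $x\in M^n$. A {\em Kakeya set} in $M^n$
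is a set that contains a line in each direction.
\end{definition}

For $k\geq 2$ put $f_k(x)=\prod_{j=2}^k (x^j-x)$. This is a monic
polynomial of degree less than $k^2$. Our main estimate says that a
single element of $R$ that is far from being a root of $f_k$ forces all
Kakeya sets to be large.

\begin{theorem}
\label{thm:main}
Suppose that $|M[f_k(a)]|\leq |M|^{1/k}$ for some $a\in R$. Then for
every $n$ and every Kakeya set $K\subseteq M^n$,
$$|K|\geq |M|^{(1-20/\log k)\,n}.$$
\end{theorem}

A hypothesis of this kind is also necessary, and so we obtain a
classification.

\begin{theorem}
\label{thm:class}
For a sequence $R_1,R_2,\ldots$ of non-zero finite rings the following
are equivalent, where $o(1)$ refers to $i\to\infty$.
\begin{enumerate}
\item For each fixed $n$, Kakeya sets in $R_i^n$ have cardinality at
least $|R_i|^{n-o(1)}$.
\item Kakeya sets in $R_i^n$ have cardinality at least
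$|R_i|^{(1-o(1))n}$, uniformly in $n$.
\item For each monic $f\in\Z[x]$ we have
$\min_{a\in R_i}|R_i/f(a)R_i|=|R_i|^{o(1)}$.
\end{enumerate}
\end{theorem}

For commutative rings with a bounded number of generators the
obstruction never arises.

\begin{theorem}
\label{thm:comm}
For each $d\geq 1$ there is a constant $C_d$ with the following
property. If $R$ is a finite quotient of $\Z[x_1,\ldots,x_d]$ with
$|R|\geq 4$, then for every $n$ and every Kakeya set $K\subseteq R^n$,
$$|K|\geq |R|^{(1-C_d/\log\log|R|)\,n}.$$
\end{theorem}

\begin{remark}
The error terms in Theorems~\ref{thm:main} and~\ref{thm:comm} are
optimal up to the constants (see Appendix~\ref{app}). The bounds extend
to arbitrary sets of directions (Proposition~\ref{prop:dir}) and to
sets containing a constant fraction of each line
(Proposition~\ref{prop:entropy}). Examples on both sides of
Theorem~\ref{thm:class} are given at the end of
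Section~\ref{sec:cons}.
\end{remark}

Wolff~\cite{Wolff} proposed the finite field Kakeya problem as a model
for the Euclidean one, and Dvir~\cite{Dvir} solved it. Saraf and
Sudan~\cite{SS} brought multiplicities into the argument and obtained
the first bound of the form $(\beta q)^n$, which remains strong when the
dimension grows. The constant was improved to $\beta=1/(2-1/q)$ by
Dvir, Kopparty, Saraf and Sudan~\cite{DKSS}, and Bukh and
Chao~\cite{BC} found the exact asymptotic density for fixed $n$.

A finite field has only one scale, and for this reason Ellenberg,
Oberlin and Tao~\cite{EOT} and Hickman and Wright~\cite{HW} raised the
problem over rings such as $\F_q[x]/(x^h)$ and $\Z/N\Z$. It was solved
for square-free $N$ by Dhar and Dvir~\cite{DD}, for prime powers by
Arsovski~\cite{Ars}, for all $N$ by Dhar~\cite{Dhar}, and for
$\F_q[x]/(x^h)$ by Salvatore~\cite{Sal}. All of these rings are products
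of quotients of discrete valuation rings. A few other cases follow by
restricting the parameter $t$ to a subring of this type. That device
does not reach a ring as simple as $(\Z/4\Z)[x]/(x^h)$, and we know of
no earlier result for it, nor of a criterion for general rings.

Our starting point is Arsovski's idea of placing the Kakeya set inside
the open unit polydisc over a valued field. A line becomes an analytic
curve, and reduction modulo the maximal ideal forgets its position but
retains its direction. Arsovski used roots of unity for this purpose,
Salvatore used Lubin--Tate modules, and Dhar combined roots of unity
with multiplicities. In all three the parameter $t$ runs over a subset
of a one-dimensional disc, which is what ties the method to discrete
valuation rings. The main new step here is a construction of higher
dimension. We realize $\Z[b]/(p^e,b^H)$ as the torsion of a deformed
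Frobenius map on Witt vectors of length $e$, and show that the method of
multiplicities applies to it, with a loss that can be bounded for every
module over this ring. A splitting argument then reduces an arbitrary
module over an arbitrary finite ring to this case and to the
Lubin--Tate case.

\section{Preliminaries}

Define the {\em loss} $\delta_R(M)$ to be the least $\delta\geq0$ such
that, for all $n$, every Kakeya set in $M^n$ has at least
$(2^{-\delta}|M|)^n$ points. We use the same notation when $R$ is
infinite, since it then acts on $M$ through a finite quotient. If
$S\to R$ is a ring homomorphism, then a Kakeya set over $R$ is also one
over $S$, and so $\delta_R(M)\leq\delta_S(M)$.

The first proposition is a standard use of random translates and tensor
powers; arguments of this kind appear in~\cite{EOT,GR}.

\begin{proposition}
\label{prop:dir}
If $K\subseteq M^n$ contains a line in each direction of a set
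$D\subseteq M^n$, then $|K|\geq 2^{-n\delta_R(M)}|D|$.
\end{proposition}

\begin{proof}
We may assume that $D$ is not empty. Choosing translates at random, we
can cover $M^n$ by at most $(1+n\ln|M|)|M|^n/|D|$ sets $D+v$. The union
of the sets $K+tv$, over these $v$ and all $t\in R$, is a Kakeya set.
Hence
$$|K|\geq \frac{2^{-n\delta_R(M)}|D|}{|R|\,(1+n\ln|M|)}.$$
Apply this to $K^m$ and $D^m$ in $M^{nm}$, take $m$th roots, and let
$m\to\infty$.
\end{proof}

\begin{proposition}
\label{prop:split}
If $R$ is commutative and $c\in R$, then
$$\delta_R(M)\leq\delta_R(cM)+\delta_R(M/cM)+\log|cM\cap M[c]|.$$
\end{proposition}

\begin{proof}
Let $K\subseteq M^n$ be a Kakeya set, and let a bar denote the image in
$(M/cM)^n$. Let $K'$ be the set of pairs
$(\bar z,u)\in(M/cM)^n\times(cM)^n$ such that the part of $K$ lying in
the coset $\bar z$ contains a line in direction $u$. Each coset is a
translate of $(cM)^n$. Applying Proposition~\ref{prop:dir} in each of
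them gives $|K'|\leq 2^{n\delta_R(cM)}|K|$.

Suppose that $x+Ry\subseteq K$. For each $t\in R$, the line
$(x+ty)+R(cy)$ lies in $K$, so $(\bar x+t\bar y,cy)\in K'$. Thus the
fibre of $K'$ over $u$ contains a line in direction $\bar y$ whenever
$cy=u$. Applying Proposition~\ref{prop:dir} to each fibre, we find that
the number of distinct pairs $(\bar y,cy)$ is at most
$2^{n\delta_R(M/cM)}|K'|$. This number equals
$(|M|/|cM\cap M[c]|)^n$.
\end{proof}

When $c$ is idempotent the last term vanishes. So the loss is
subadditive over the factors of a product of commutative rings.

The Hasse derivatives of a polynomial $g$ are defined by
$g(X+U)=\sum_\alpha g^{(\alpha)}(X)U^\alpha$. We say that $g$ vanishes
with {\em multiplicity} $m$ at a point if $g^{(\alpha)}$ vanishes there
for all $|\alpha|<m$. In that case $g^{(\alpha)}$ vanishes there with
multiplicity $m-|\alpha|$. Also, if $g$ vanishes with multiplicity $m$
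at $\Gamma(\tau)$, where $\Gamma$ is a tuple of polynomials or convergent
power series, then $g\circ\Gamma$ does so at $\tau$ (see~\cite{DKSS}).

Next we need a Schwartz--Zippel lemma for valuations. It combines the
multiplicity version of~\cite{DKSS} with the use of valuations
in~\cite{Ars}. Let $\kappa$ be a field, let $v$ be the $s$-adic valuation
on $\kappa((s))$, and fix an integer $N\geq1$. Let $\gamma$ be a random
vector in $\kappa[[s]]^u$ that takes finitely many values, and let
$c_1,\ldots,c_u>0$. We call $\gamma$ {\em $(c_1,\ldots,c_u)$-spread} if
$${\bf E}\bigl[\min(N,v(\gamma_j-\rho))\bigm|
\gamma_1,\ldots,\gamma_{j-1}\bigr]\leq c_j$$
for every $j$, every value of $\gamma_1,\ldots,\gamma_{j-1}$, and every
$\rho$ in a valued extension field of $\kappa((s))$. For
$P\in\kappa[X_1,\ldots,X_u]$, let $w_\gamma(P)$ be the least valuation of
a coefficient of $P(\gamma+s^NU)$ as a polynomial in $U$. That is,
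$$w_\gamma(P)=\min_\alpha\bigl(v(P^{(\alpha)}(\gamma))+N|\alpha|\bigr).$$

\begin{proposition}
\label{prop:sz}
If $\gamma$ is $(c_1,\ldots,c_u)$-spread and
$P\in\kappa[X_1,\ldots,X_u]$ is non-zero, then $P$ contains a monomial
$X^\beta$ with $\sum_j c_j\beta_j\geq{\bf E}[w_\gamma(P)]$.
\end{proposition}

\begin{proof}
We induct on $u$. For $u=0$ the polynomial is a non-zero element of
$\kappa$ and has valuation $0$. Otherwise let $\beta_u$ be the degree of
$P$ in $X_u$, and let $P_0(X_1,\ldots,X_{u-1})$ be its leading
coefficient. Fix $\gamma'=(\gamma_1,\ldots,\gamma_{u-1})$. By Gauss's
lemma, the least valuation of a coefficient defines a valuation on a
polynomial ring over a valued field. Extend it to an algebraic closure of
$\kappa((s))(U')$, where $U'=(U_1,\ldots,U_{u-1})$, and factor
$$P(\gamma'+s^NU',X_u)=P_0(\gamma'+s^NU')\prod_{i=1}^{\beta_u}(X_u-\rho_i).$$
Substituting $X_u=\gamma_u+s^NU_u$ gives
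$w_\gamma(P)=w_{\gamma'}(P_0)+\sum_i\min(N,v(\gamma_u-\rho_i))$. The
roots $\rho_i$ depend only on $\gamma'$. Hence
${\bf E}[w_\gamma(P)]\leq{\bf E}[w_{\gamma'}(P_0)]+c_u\beta_u$, and we
apply the induction hypothesis to $P_0$.
\end{proof}

We will check that a vector is spread by the following calculation.

\begin{proposition}
\label{prop:tree}
Let $\xi$ be uniform on a set $B\subseteq\kappa[[s]]$ of size $q^h$, and
let $w\geq Nq^{-h}$. Suppose that for each $\xi_0\in B$ and $0\leq l<h$,
exactly $(q-1)q^{h-l-1}$ elements of $B$ differ from $\xi_0$ by an
element of valuation $wq^l$. Then for every $\rho$ as above,
$${\bf E}[\min(N,v(\xi-\rho))]\leq w\,(1+h(1-1/q)).$$
\end{proposition}

\begin{proof}
Choose $\xi_0\in B$ to maximize $v(\xi_0-\rho)$. The ultrametric
inequality gives $v(\xi-\rho)\leq v(\xi-\xi_0)$. The event $\xi=\xi_0$
contributes at most $Nq^{-h}\leq w$ to the expectation, and each of the
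$h$ values of $l$ contributes at most $w(1-1/q)$.
\end{proof}

Finally we recall two classical constructions. For a power $q$ of a prime
$p$, let $\Z_q$ denote the ring of integers of the unramified extension
of ${\mathbb Q}_p$ with residue field $\F_q$. Let ${\mathbb C}_p$ be the
completed algebraic closure of ${\mathbb Q}_p$.

\begin{fact}[Lubin and Tate~\cite{LT}]
\label{fact:lt}
There are a commutative formal group law ${\cal F}(X,Y)$ over $\Z_q$ and
a ring homomorphism $y\mapsto\phi_y(z)=yz+\cdots$ from $\Z_q$ to its
endomorphisms, with $\phi_p(z)=pz+z^q$. The roots of $\phi_{p^H}$ lie in
the open unit disc of ${\mathbb C}_p$ and form a free
$\Z_q/p^H$-module of rank one.
\end{fact}

\begin{fact}[Witt vectors, see~{\cite[Chapter II, \S6]{Serre}}]
\label{fact:witt}
For commutative $\F_p$-algebras $A$ there is a functorial commutative
ring structure $W_e(A)$ on the vectors $z=(z_0,\ldots,z_{e-1})\in A^e$,
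with zero element $(0,\ldots,0)$ and the following properties.
\begin{enumerate}
\item The $i$th coordinate of $z+z'$ is $z_i+z_i'$ plus a polynomial over
$\F_p$ in the coordinates of index less than $i$. It is homogeneous of
degree $p^i$ when $z_j$ and $z'_j$ have weight $p^j$.
\item The map $F(z)=(z_0^p,\ldots,z_{e-1}^p)$ is a ring endomorphism,
and $pz=(0,z_0^p,\ldots,z_{e-2}^p)$.
\item With $[\theta]=(\theta,0,\ldots,0)$ we have
$[\theta]z=(\theta z_0,\theta^pz_1,\ldots,\theta^{p^{e-1}}z_{e-1})$.
\end{enumerate}
\end{fact}

In particular, if $z'_0=\cdots=z'_{i-1}=0$, then $z+z'$ begins with
$z_0,\ldots,z_{i-1},z_i+z'_i$.

\section{Proof of Theorem~\ref{thm:main}}

Let $C$ be an algebraically closed field that is complete for a
non-trivial non-archimedean absolute value. Let $\cO$ be its valuation
ring, $\fm$ the maximal ideal, and $\kappa=\cO/\fm$. Let $\cA$ be either
the polynomial ring $\cO[z_0,\ldots,z_{e-1}]$ or, with $e=1$, the power
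series ring $\cO[[z_0]]$. For $G\in\cA$, let $G^*\in\kappa[[s]]$ be
obtained by reducing the coefficients modulo $\fm$ and substituting
$z=(s,0,\ldots,0)$. The map $G\mapsto G^*$ is a ring homomorphism.

We say that a finite set $T\subseteq\fm^e$ has {\em thickness} $N$ if,
for all $m$, every $G\in\cA$ that vanishes with multiplicity $m$ at all
points of $T$ satisfies $v(G^*)\geq mN$. The next lemma is the method of
multiplicities in this setting.

\begin{lemma}
\label{lem:mult}
Let $T$ have thickness $N$. Suppose that $\iota:M\to\cO^u$ and
$\gamma:M\to\kappa[[s]]^u$ are maps such that:
\begin{enumerate}
\item[(a)] for all $x,y\in M$ there is $\Gamma\in\cA^u$ with
$\Gamma(T)\subseteq\iota(x+Ry)$ and $\Gamma^*=\gamma(y)$;
\item[(b)] for uniform $y\in M$, the vector $\gamma(y)$ is
$(c_1,\ldots,c_u)$-spread.
\end{enumerate}
Then every Kakeya set in $M^n$ has at least $\prod_j(N/c_j)^n$ points.
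\end{lemma}

\begin{proof}
The hypotheses pass from $M$ to $M^n$, with the list $c_1,\ldots,c_u$
repeated $n$ times. So we may take $n=1$. Suppose that $K\subseteq M$ is
a Kakeya set with $|K|<\prod_j(N/c_j)$. As $m\to\infty$, the number of
monomials $X^\beta$ with $\sum_jc_j\beta_j<mN$ is
$(1+o(1))\frac{m^u}{u!}\prod_j(N/c_j)$. Vanishing with multiplicity $m$
on $\iota(K)$ imposes at most $(1+o(1))\frac{m^u}{u!}|K|$ linear
conditions. So for large $m$, some non-zero $g\in C[X_1,\ldots,X_u]$ built
from these monomials satisfies all the conditions. Divide $g$ by a
coefficient of largest absolute value. Then $g$ has coefficients in $\cO$
and its reduction $P\in\kappa[X_1,\ldots,X_u]$ is non-zero.

Given $y\in M$, choose $x$ with $x+Ry\subseteq K$, and take $\Gamma$
from~(a). For $|\alpha|<m$, the element $g^{(\alpha)}\circ\Gamma$ of $\cA$
vanishes on $T$ with multiplicity $m-|\alpha|$. Its image under $*$ is
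$P^{(\alpha)}(\gamma(y))$, which therefore has valuation at least
$(m-|\alpha|)N$. Thus $w_{\gamma(y)}(P)\geq mN$ for every $y$. By
Proposition~\ref{prop:sz}, $P$ contains a monomial with
$\sum_jc_j\beta_j\geq mN$. This contradicts the choice of $g$.
\end{proof}

We apply the lemma twice. The first application is one-dimensional.

\begin{lemma}
\label{lem:lt}
If $M=\bigoplus_{j=1}^u\Z_q/p^{h_j}$, then
$\delta_{\Z_q}(M)\leq\sum_j\log(1+h_j(1-1/q))$.
\end{lemma}

\begin{proof}
Take $C={\mathbb C}_p$, $\cA=\cO[[z]]$, $H=\max_jh_j$ and $N=q^H$. Let
$T$ be the set of roots of $\phi_{p^H}$, and let $\omega$ generate it as a
module. A series in $\cA$ that vanishes on $T$ with multiplicity $m$ is
divisible in $\cA$ by $\prod_{\tau\in T}(z-\tau)^m$, which reduces to
$z^{mN}$. So $T$ has thickness $N$.

Identify the $j$th summand of $M$ with $p^{H-h_j}\Z_q/p^H\Z_q$, and fix a
representative in $\Z_q$ for each class modulo $p^H$. Put
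$$\iota(x)_j=\phi_{x_j}(\omega),\qquad
\Gamma_j(z)={\cal F}(\iota(x)_j,\phi_{y_j}(z)),\qquad
\gamma(y)_j=\phi_{y_j}^*.$$
Then $\Gamma(\phi_t(\omega))=\iota(x+ty)$. Also $\Gamma^*=\gamma(y)$,
because $\iota(x)_j\in\fm$. This proves~(a).

The series ${\cal F}(X,Y)-X$ is $Y$ times a unit. So for
$y,y'\in\Z_q$ we have $v(\phi_y^*-\phi_{y'}^*)=v(\phi^*_{y-y'})$, and
this equals $q^i$ when $y-y'$ is $p^i$ times a unit. The coordinates of
$\gamma(y)$ are independent, and Proposition~\ref{prop:tree} applies to
the $j$th one with $w=q^{H-h_j}$. This proves~(b) with
$N/c_j=q^{h_j}/(1+h_j(1-1/q))$.
\end{proof}

The second application treats a group of bounded exponent that carries a
nilpotent endomorphism with a small kernel.

\begin{lemma}
\label{lem:witt}
Let $M$ be a finite abelian group with $p^eM=0$, and let $b$ be a
nilpotent endomorphism of $M$. Put $\ell=\log|M|$ and
$\sigma=\log|M[b]|$. Then
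$$\delta_{\Z[b]}(M)\leq e^2\sigma+2\sqrt{e\sigma\ell}.$$
\end{lemma}

\begin{proof}
Choose $H\geq1$ with $b^H=0$, and put $N=p^H$. Regard $M$ as a module over
$\Lambda=\Z[b]/(p^e,b^H)$, where $b$ is now a variable. Write
$|M[b]|=p^r$. The Pontryagin dual $\widehat M$ satisfies
$|\widehat M/b\widehat M|=p^r$, so it is generated by $r$ elements. Also
$\widehat\Lambda\cong\Lambda$, since the coefficient of $b^{H-1}$ in a
product is a perfect pairing. Dualizing a surjection
$\Lambda^r\to\widehat M$, we may therefore assume that
$M\subseteq\Lambda^r$.

\medskip\noindent{\bf The set $T$:}
Take $C$ of characteristic $p$, let $\cA=\cO[z_0,\ldots,z_{e-1}]$, and fix
a non-zero $\theta\in\fm$. Consider the additive endomorphisms
$$\Phi(z)=F(z)+[\theta]z,\qquad\Psi=\Phi^H$$
of $W_e$, where $\Phi^H$ is the $H$-fold iterate. Their coordinates lie in
$\cA$. Let $T$ be the kernel of $\Psi$ on $W_e(C)$. By
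Fact~\ref{fact:witt},
$$\Phi_i=z_i^p+\theta^{p^i}z_i+Q_i(z_0,\ldots,z_{i-1}),$$
where $Q_i$ has coefficients in $\cO$ and no constant term. Hence the
Jacobian matrix of $\Phi$ is everywhere invertible. Solving for one
coordinate at a time, we also see that every point of $C^e$ has exactly
$p^e$ preimages, and that the preimages of points of $\fm^e$ lie in
$\fm^e$. So $T\subseteq\fm^e$ and $|T|=N^e=|\Lambda|$.

Make $T$ a $\Lambda$-module by letting $b$ act as $\Phi$. Choose
$\omega'\in\ker\Phi$ with $\omega'_0\neq0$, and choose $\omega$ with
$\Phi^{H-1}(\omega)=\omega'$. Then $\omega\in T$ and
$p^{e-1}b^{H-1}\omega\neq0$. Every non-zero ideal of $\Lambda$ contains
$p^{e-1}b^{H-1}$, so $t\mapsto t\omega$ is an isomorphism from $\Lambda$
to $T$.

\medskip\noindent{\bf Thickness:}
Give $z_j$ weight $p^j$. Expanding $(F+[\theta])^H$ expresses $\Psi(z)$
as the Witt sum of $F^H(z)$ and terms $[\theta']F^l(z)$ with $l<H$ and
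$\theta'\in\fm$. By the homogeneity of Witt addition, $\Psi_i-z_i^N$ has
coefficients in $\fm$ and weighted degree less than that of $z_i^N$.
Consider the products
$$z^\mu\Psi^\nu=\prod_i z_i^{\mu_i}\Psi_i^{\nu_i}\qquad
(0\leq\mu_i<N,\ \nu_i\geq0).$$
Each equals $z^{\mu+N\nu}$ plus terms of smaller weighted degree, and
every monomial occurs exactly once as $z^{\mu+N\nu}$. So these products
form an $\cO$-basis of $\cA$ and a $C$-basis of $C[z]$. In particular,
$C[z]$ is free over the polynomial ring $C[\Psi_0,\ldots,\Psi_{e-1}]$ with
basis $\{z^\mu\}$. If $I$ is the ideal of $C[z]$ generated by the
$\Psi_i$, it follows that $I^m$ is spanned by the products with
$|\nu|\geq m$.

Since the Jacobian of $\Psi$ is invertible, $I$ is the product of the
maximal ideals of the points of $T$. So a polynomial $G\in\cA$ that
vanishes on $T$ with multiplicity $m$ lies in $I^m$. By uniqueness of the
expansion, it is a combination of the products with $|\nu|\geq m$ with
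coefficients in $\cO$. Its reduction modulo $\fm$ then involves only
monomials $z^{\mu+N\nu}$ of total degree at least $mN$. Thus $T$ has
thickness $N$.

\medskip\noindent{\bf The curves:}
Write the components of $y\in M\subseteq\Lambda^r$ as
$y_j=\sum_{l<H}y_{jl}b^l$ with $y_{jl}\in\Z/p^e\Z$. For $1\leq j\leq r$
define Witt vectors
$$\iota(x)_j=x_j\omega,\qquad
\Gamma_j(z)=x_j\omega+\sum_{l<H}y_{jl}\Phi^l(z),\qquad
\gamma(y)_j=\sum_{l<H}y_{jl}\,[s^{p^l}],$$
where all sums are Witt sums. Listing their coordinates gives tuples of
length $u=re$. We have $\Gamma(t\omega)=\iota(x+ty)$. Modulo $\fm$, the
point $x_j\omega$ becomes $0$ and $\Phi$ becomes $F$, so
$\Gamma^*=\gamma(y)$. This proves condition~(a) of Lemma~\ref{lem:mult}.

\medskip\noindent{\bf Spread:}
Order the coordinates $(j,i)$, with $1\leq j\leq r$ and $0\leq i<e$,
lexicographically. The submodules
$$M_{j,i}=\{y\in M: y_1=\cdots=y_{j-1}=0,\ y_j\in p^i\Lambda\}
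\qquad(0\leq i\leq e)$$
form a chain from $M$ to $0$, with $M_{j,e}=M_{j+1,0}$. The quotient
$M_{j,i}/M_{j,i+1}$ embeds as an ideal in
$p^i\Lambda/p^{i+1}\Lambda\cong\F_p[b]/(b^H)$. Let this ideal be
$(b^{H-h_{ji}})$. Then $\prod_{j,i}p^{h_{ji}}=|M|$.

The map $\gamma$ is additive for Witt addition. Suppose that
$y-y'\in M_{j,i}$ has image $\sum_la_lb^l$ in this ideal. By
Fact~\ref{fact:witt}, the vectors $\gamma(y)$ and $\gamma(y')$ agree in
all coordinates before $(j,i)$, and in coordinate $(j,i)$ they differ by
$$\Bigl(\sum_la_ls^{p^l}\Bigr)^{p^i}.$$
This difference is zero only if all the $a_l$ are zero. Otherwise it has
valuation $p^{i+l}$, where $l$ is least with $a_l\neq0$. Hence
conditioning on the coordinates before $(j,i)$ is the same as restricting
$y$ to a coset of $M_{j,i}$. On such a coset, Proposition~\ref{prop:tree}
applies with $q=p$, $h=h_{ji}$ and $w=p^{i+H-h_{ji}}$. So~(b) holds with
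$N/c_{ji}=p^{h_{ji}-i}/(1+h_{ji})$.

Lemma~\ref{lem:mult} now gives
$$\delta_\Lambda(M)\leq\sum_{j,i}\bigl(i\log p+\log(1+h_{ji})\bigr).$$
The terms $i\log p$ sum to at most $e^2r\log p=e^2\sigma$. Since
$\log(1+h)\leq2\sqrt h$, the Cauchy--Schwarz inequality bounds the
remaining terms by $2(re\sum h_{ji})^{1/2}\leq2\sqrt{e\sigma\ell}$.
\end{proof}

Lemma~\ref{lem:lt} is effective on long cyclic factors, and
Lemma~\ref{lem:witt} on short ones. We combine them by cutting the module
at a scale where the cut is cheap.

\begin{lemma}
\label{lem:nil}
Let $M$ be a finite abelian $p$-group and let $b$ be a nilpotent
endomorphism of $M$. Put $\ell=\log|M|$ and $\sigma=\log|M[b]|$. Then for
every real $E>1$,
$$\delta_{\Z[b]}(M)\leq\frac{4\ell}{\log E}+E^2\sigma+2\sqrt{E\sigma\ell}.$$
\end{lemma}

\begin{proof}
Let $e\leq E$ be one of $1,2,4,\ldots$, and apply
Proposition~\ref{prop:split} with $c=p^e$. The kernel of $b$ on $M/p^eM$
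has the same size as its cokernel, which is a quotient of $M/bM$. So
Lemma~\ref{lem:witt} bounds $\delta_{\Z[b]}(M/p^eM)$ by
$E^2\sigma+2\sqrt{E\sigma\ell}$.

For the other two terms, write $M=\bigoplus_j\Z/p^{h_j}\Z$ as a group.
Lemma~\ref{lem:lt} with $q=p$ gives
$$\delta_{\Z[b]}(p^eM)+\log|p^eM\cap M[p^e]|
\leq\sum_{j:\,h_j>e}(\log h_j+e\log p).$$
Sum the right side over all powers of two $e$. A cyclic factor of length
$h$ contributes at most $\lceil\log h\rceil\log h+2h\log p\leq4h\log p$,
so the total is at most $4\ell$. There are more than $\log E$ choices of
$e\leq E$, and one of them contributes at most $4\ell/\log E$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
The subring $\Z[a]$ of $R$ is finite and commutative, so it is a product
of local rings $S_i$. Let $M=\bigoplus_iM_i$ be the corresponding
decomposition. By Proposition~\ref{prop:split},
$\delta_R(M)\leq\sum_i\delta_{S_i}(M_i)$. Put $b=f_k(a)$,
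$\ell=\log|M|$, $\ell_i=\log|M_i|$ and $\sigma_i=\log|M_i[b]|$. Then
$\sum_i\ell_i=\ell$ and $\sum_i\sigma_i\leq\ell/k$.

Let $\F_q$ be the residue field of $S_i$. Suppose first that $q>k$. By
Hensel's lemma $S_i$ is a $\Z_q$-algebra. Since $\log(1+h)\leq h$ for
integers $h\geq0$, Lemma~\ref{lem:lt} gives
$\delta_{S_i}(M_i)\leq\ell_i/\log q$. These factors contribute at most
$\ell/\log k$ in total.

If $q\leq k$, then $x^q-x$ divides $f_k$, and so $b$ is nilpotent on
$M_i$. Apply Lemma~\ref{lem:nil} with $E=k^{1/3}$. By the Cauchy--Schwarz
inequality, these factors contribute at most
$$\frac{12\ell}{\log k}+k^{2/3}\cdot\frac{\ell}{k}
+2\sqrt{k^{1/3}\cdot\frac{\ell}{k}\cdot\ell}
=\frac{12\ell}{\log k}+\frac{3\ell}{k^{1/3}}.$$
As $\log k\leq2k^{1/3}$, we conclude that
$\delta_R(M)\leq20\ell/\log k$.
\end{proofof}

\section{Proofs of Theorems~\ref{thm:class} and~\ref{thm:comm}}
\label{sec:cons}

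\begin{proofof}{Theorem~\ref{thm:class}}
If (3) holds, then for each $k$ the hypothesis of
Theorem~\ref{thm:main} holds with $M=R_i$ for all large $i$. This gives
(2), which implies (1). Suppose that (3) fails. Then there are a monic $f$
of degree $D\geq1$ and an $\eta>0$ such that, for infinitely many $i$,
every $t\in R_i$ satisfies $|R_i[f(t)]|\geq|R_i|^\eta$. For these $i$ and
$n=D\lceil2/\eta\rceil$, Proposition~\ref{prop:upper} in the appendix
gives Kakeya sets of cardinality at most $|R_i|^{n-1}$. So (1) fails.
\end{proofof}

To prove Theorem~\ref{thm:comm} we must find the element $a$. The
following lemma does this in a local ring, even when the residue field
is too small to supply a generic linear form.

\begin{lemma}
\label{lem:elt}
Let $S$ be a finite commutative local ring of length $L$ whose maximal
ideal $\fn$ is generated by $d+1$ elements. Then for some $a\in\fn$ the
length of $S/aS$ is at most $4\lceil\log(L+d+1)\rceil\,L^{1-2^{-d}}$.
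\end{lemma}

\begin{proof}
Let $B$ be a finite-dimensional commutative algebra. For $u,u'\in B$ we
have
$$\dim B/(u)+\dim B/(u')-\dim B/(u,u')\ \leq\ \dim B/(uu')
\ \leq\ \dim B/(u)+\dim B/(u').$$
The first inequality holds because $(uu')\subseteq(u)\cap(u')$, and the
second because $(u)/(uu')$ is a quotient of $B/(u')$. Use the first with
$u=u_1\cdots u_{j-1}$ and $u'=u_j$, and the second in $B/(u_j)$. Summing
over $j$ gives, for any $u_1,\ldots,u_m\in B$,
\begin{equation}
\label{eq:ie}
\dim B\geq\sum_i\dim B/(u_i)-\sum_{i<j}\dim B/(u_i,u_j).
\end{equation}

Let $\F_q=S/\fn$, $D=\lceil\log(L+d+1)\rceil$ and $Q=q^D$. Let
$A_0=\bigoplus_i\fn^i/\fn^{i+1}$ and $A=A_0\otimes_{\F_q}\F_Q$. This
algebra has dimension $L$ and is generated by elements $x_0,\ldots,x_d$ of
degree one. For $\alpha\in\F_Q$ put $u_\alpha=\sum_i\alpha^ix_i$. Let
$\lambda_j$ be the average dimension of the quotient of $A$ by $j$ of
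these elements, with distinct indices. By the Vandermonde determinant,
$\lambda_{d+1}=1$.

Let $1\leq j\leq d$ and $m=\lceil\sqrt{L/\lambda_{j+1}}\,\rceil\leq L$.
Choose $j-1+m$ distinct indices at random. Apply~(\ref{eq:ie}) to the last
$m$ elements, in the quotient of $A$ by the first $j-1$. Taking
expectations,
$$\lambda_j\leq\frac Lm+\frac{m-1}2\lambda_{j+1}\leq2\sqrt{L\lambda_{j+1}}.$$
Thus $\lambda_j/4L\leq(\lambda_{j+1}/4L)^{1/2}$, and so
$\lambda_1\leq4L^{1-2^{-d}}$.

Fix $\alpha$ with $\dim A/(u_\alpha)\leq\lambda_1$. The product $\nu$ of
the images of $u_\alpha$ under the $D$ automorphisms of $\F_Q$ over $\F_q$
lies in $\fn^D/\fn^{D+1}$, and $\dim A_0/(\nu)\leq D\lambda_1$. Lift $\nu$
to $a\in\fn^D$. The associated graded ring of $S/aS$ is a quotient of
$A_0/(\nu)$, which proves the lemma.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:comm}}
Put $\ell=\log|R|$ and $k=\lfloor\ell^{\,2^{-d}/(2d+6)}\rfloor$. By
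enlarging $C_d$ we may assume that $\ell$ is large in terms of $d$. We
choose the component of $a$ separately in each local factor $S$ of $R$.

If the residue field of $S$ has more than $k^2$ elements, choose $a$ so
that $f_k(a)$ is a unit of $S$. There are at most $k^{2d+2}$ other
factors, since there are only $q^d$ homomorphisms from
$\Z[x_1,\ldots,x_d]$ to $\F_q$. Each has length at most $\ell$, and its
maximal ideal is generated by $d+1$ elements. In these factors take $a$
from Lemma~\ref{lem:elt}. Then $f_k(a)$ is $a^{k-1}$ times a unit, so the
length of $S/f_k(a)S$ is at most $k$ times that of $S/aS$. Altogether,
$$\log|R/f_k(a)R|\leq k^{2d+3}\cdot2\log k\cdot
4\lceil\log(\ell+d+1)\rceil\,\ell^{1-2^{-d}}\leq\ell/k.$$
Theorem~\ref{thm:main} now applies, and $\log k=\Omega_d(\log\log|R|)$.
\end{proofof}

Because the bounds are uniform in $n$, they also have a statistical form,
like the one used for mergers in~\cite{DKSS}. The passage between sets and
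Shannon entropy ${\bf H}$ is the one familiar from~\cite{GR}.

\begin{proposition}
\label{prop:entropy}
Let $X$ and $Y$ be jointly distributed random variables in $M^n$. Then
$$\frac1{|R|}\sum_{t\in R}{\bf H}(X+tY)\geq{\bf H}(Y)-n\delta_R(M).$$
Consequently, if for each $y$ there is an $x$ such that $x+ty\in K$ for at
least $\lambda|R|$ values of $t$, where $\lambda>0$, then
$\log|K|\geq n\log|M|-(n\delta_R(M)+1)/\lambda$.
\end{proposition}

\begin{proof}
Let $h$ denote the average on the left. For each $t'\in R$ take $m$
copies of $(X+t'Y,Y)$, all independent, and concatenate them into a pair
$(X',Y')$ in dimension $nm|R|$. By the law of large numbers, as
$m\to\infty$ there is an event of probability at least $1/2$ with two
properties. On it, each $X'+tY'$ lies in a set $K_t$ of size
$2^{m|R|(h+o(1))}$, and $Y'$ takes only values of probability at most
$2^{-m|R|({\bf H}(Y)-o(1))}$. Then $\bigcup_tK_t$ contains lines in at
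least $2^{m|R|({\bf H}(Y)-o(1))}$ directions, and
Proposition~\ref{prop:dir} gives the inequality.

For the second claim, let $Y$ be uniform and let $X$ be the point $x$
that goes with it. Conditioning on whether $X+tY\in K$ gives
$h\leq1+\lambda\log|K|+(1-\lambda)n\log|M|$.
\end{proof}

\begin{remark}
The criterion is easy to apply. Suppose that $R$ contains
$S[x]/(g)$, where $S$ is any finite ring and $g\in\Z[x]$ is monic of
degree $h$, and that $R$ is free over this subring. Then
$|R/f_k(x)R|\leq|R|^{k^2/h}$, so the exponent is $1-O(1/\log h)$. This
covers the $h\times h$ matrices over $S$, and the group ring $S[G]$ of any
finite group with an element of order $h$. Lemma~\ref{lem:elt} likewise
gives condition~(3) for finite quotients of $\Z_p[[x_1,\ldots,x_d]]$ of
growing size.

On the other hand, as $m\to\infty$ the conjecture fails for
$\F_2[x_1,\ldots,x_m]/(x_1^2,\ldots,x_m^2)$, where $t^4=t^2$ for all $t$.
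It also fails for the truncated free algebras
$\F_2\langle x,y\rangle/(x,y)^m$, where $t^2-t$ always annihilates the top
degree, which has more than half of the dimension. So
Theorem~\ref{thm:comm} needs both commutativity and the bound on the
number of generators.
\end{remark}

\begin{remark}
We do not determine $\delta_R(R)$ exactly, even for a fixed finite field.
There Lemma~\ref{lem:lt} gives the bound $\log(2-1/q)$ of~\cite{DKSS}. Our
arguments also need $t$ to range over a constant fraction of a finite ring.
They do not reach the arithmetic Kakeya conjecture of Katz and Tao
(see~\cite{GR}), in which $t$ ranges over a bounded interval of integers
and the ambient group is torsion-free.
\end{remark}

\appendix

\section{Upper bounds on Kakeya sets}
\label{app}

The first construction supplies the converse in
Theorem~\ref{thm:class}. In it, the position of each line is a linear
function of its direction, given by an integer matrix.

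\begin{proposition}
\label{prop:upper}
Let $f\in\Z[x]$ be monic of degree $D\geq1$, and suppose that
$|M[f(t)]|\geq|M|^\eta$ for all $t\in R$. Then for every $n$ there is a
Kakeya set in $M^n$ with at most $|R|\cdot|M|^{n-\eta\lfloor n/D\rfloor}$
points.
\end{proposition}

\begin{proof}
Write $f=x^D+\sum_{i<D}a_ix^i$, and define $A:M^D\to M^D$ by
$$A(y_0,\ldots,y_{D-1})=\Bigl(y_1,\ldots,y_{D-1},-\sum_{i<D}a_iy_i\Bigr).$$
The equation $Ay=ty$ holds exactly when $y_i=t^iy_0$ for all $i$ and
$f(t)y_0=0$. So the image $I_t$ of the additive map $y\mapsto ty-Ay$ has
at most $|M|^{D-\eta}$ elements. Write $n=mD+n'$ with $0\leq n'<D$, and put
$K=\bigcup_{t\in R}I_t^m\times M^{n'}$. Given a direction $y$, let $x$
equal $-Ay$ on each of the first $m$ blocks of $D$ coordinates, and $0$
elsewhere. Then $x+ty\in K$ for all $t$.
\end{proof}

The second construction shows that the error terms are optimal. It is the
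quadratic construction of Mockenhaupt and Tao~\cite{MT} and of Dvir
(see~\cite{SS}). Let $N$ be a product of $j$ distinct odd primes, and let
$R=\Z/N\Z$. The set $\Sigma$ of squares in $R$ has at most $(2/3)^jN$
elements. Since $y^2+ty=(y+t/2)^2-t^2/4$, the union
$\bigcup_t(\Sigma-t^2/4)^n$ is a Kakeya set with at most $N|\Sigma|^n$
points. Letting $n\to\infty$ gives $\delta_R(R)\geq j\log(3/2)$.

If $N$ is a prime between $k^2$ and $2k^2$, then the hypothesis of
Theorem~\ref{thm:main} holds, and $\delta_R(R)=\Omega(\log|R|/\log k)$.
If $N$ is the product of the first $j$ odd primes, then
$\delta_R(R)=\Omega(\log|R|/\log\log|R|)$, which matches
Theorem~\ref{thm:comm}.

\end{document}
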